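\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\MM}{{\rm M}^{1,p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Unique continuation for quasilinear equations in the plane]{Unique continuation for quasilinear equations with natural growth and measurable coefficients in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong unique continuation property for a class of elliptic equations in the plane modeled on $-\Delta_p u=\sigma|u|^{p-2}u$, for every $1<p<\infty$. The principal part may have merely measurable coefficients, terms with natural growth in the gradient are allowed, and the lower order coefficients are taken from spaces of Sobolev multipliers. For $p>2$ the potential $\sigma$ can be any distribution in $W^{-1,p/(p-1)}_{\loc}$. In particular, a nonconstant $\cA$-harmonic function in a simply connected planar domain has nonzero gradient almost everywhere, and it is a harmonic function composed with a homeomorphism.

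As an application, we obtain Courant's nodal domain theorem for the $p$-Laplacian in every bounded planar domain.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec1}

This paper is concerned with the zeros of solutions to the quasilinear elliptic equation
\begin{equation}\label{gen}
-\dv \cA(x,u,\nabla u)=\cB(x,u,\nabla u)\quad\text{in }\Om,
\end{equation}
where $\Om$ is a connected open subset of $\RR^2$. The principal part is of $p$-Laplace type, $1<p<\infty$, and $\cB$ may grow like $|\nabla u|^p$. The exact hypotheses are given in Section \ref{Sec2}. We write $p'=p/(p-1)$.

The two examples to keep in mind are the equation of Schr\"odinger type
\begin{equation}\label{schr}
-\dv\big(\alpha(x)|\nabla u|^{p-2}\nabla u\big)=\sigma\,|u|^{p-2}u
\end{equation}
and the equation with natural growth in the gradient
\begin{equation}\label{kpz}
-\dv\big(\alpha(x)|\nabla u|^{p-2}\nabla u\big)=\beta(x)|\nabla u|^p .
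\end{equation}
Here $\alpha,\beta$ are bounded measurable functions, $\inf\alpha>0$, and solutions are understood in the weak sense in $W^{1,p}_{\loc}(\Om)$.

The existence theory for such equations is naturally expressed through the space $\MM(D)$ of Sobolev multipliers on an open set $D$. It consists of the functions $g\in L^p(D)$ for which
\begin{equation}\label{mult}
\int_D|g|^p|\varphi|^pdx\le C\int_{\RR^2}(|\nabla\varphi|^p+|\varphi|^p)\,dx\qquad\forall\varphi\in C_c^\infty(\RR^2).
\end{equation}
Adimurthi and Phuc \cite{AP} showed, in every dimension and up to the size of the constants, that the Dirichlet problem for $-\Delta_pU=|\nabla U|^p+\sigma$ has a solution with $|\nabla U|\in\MM$ exactly when $\sigma=\dv F$ with $|F|^{\frac1{p-1}}\in\MM$. For such potentials of small norm they deduced the existence of positive solutions to \eqref{schr} with $\alpha=1$; see also \cite{JMV}.

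For solutions that change sign, the first question is \emph{unique continuation}: can a nontrivial solution vanish on an open set, or to infinite order at a point? We say that $u$ vanishes to infinite order at $x_0$ if
\[
\int_{B_r(x_0)}|u|^pdx=O(r^N)\quad\text{as }r\to0,\quad\text{for every }N.
\]
\emph{To our knowledge, for $p\ne2$ this question has been open even in the plane in two basic cases: for \eqref{schr} with $\sigma=0$ and measurable $\alpha$, and for eigenfunctions of the $p$-Laplacian.} We settle it for the general equation \eqref{gen}. For the model equations the result is the following.

\begin{theorem}\label{model}
{\rm (i)} Suppose that either $p>2$ and $\sigma=\dv F$ with $F\in L^{p'}_{\loc}(\Om,\RR^2)$, or $1<p\le2$ and $\sigma\in L^s_{\loc}(\Om)$ for some $s>2/p$. If $u\not\equiv0$ solves \eqref{schr}, then $u$ does not vanish to infinite order at any point of $\Om$, and the set $\{u=0\}$ has Lebesgue measure zero.

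\noindent{\rm (ii)} If $u$ is a nonconstant, locally bounded solution of \eqref{kpz}, then $u-u(x_0)$ does not vanish to infinite order at any $x_0\in\Om$, and $\nabla u\neq0$ a.e.\ in $\Om$.
\end{theorem}

When $p>2$ and $D$ is a disc, Morrey's inequality gives $\MM(D)=L^p(D)$. So in this range part (i) covers the whole class of potentials of \cite{AP}, with no smallness condition. Theorem \ref{model} is contained in our main result, Theorem \ref{main} below. That theorem needs neither monotonicity nor homogeneity of $\cA$, and for $p\le 2$ it allows lower order coefficients $h$ with $h^{1+\ep}\in\MM$.

Two remarks on the limits of these results are in order.

\begin{remark}
For $1<p<2$ the exponent $2/p$ cannot be lowered. Indeed, $u=\exp(-|x|^{-\delta})$ solves \eqref{schr} near the origin with $\alpha=1$ and $|\sigma|\le C|x|^{-p(1+\delta)}$. Our proof does not reach the endpoint $s=2/p$, nor the endpoint $\ep=0$ for $p\le2$.
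\end{remark}

\begin{remark}
With measurable coefficients the restriction to the plane is necessary. In dimension $n\ge3$ there are counterexamples due to Miller \cite{Mi} for $p=2$ and to Martio \cite{Ma} for $p=n$. We do not address the well-known problem of unique continuation for $\Delta_pu=0$ when $n\geq 3$.
\end{remark}

Let us describe the earlier work in the plane. For $p=2$ and measurable coefficients, unique continuation follows from the representation theorem of Bers and Nirenberg \cite{BN}. General linear equations in divergence form with lower order terms were treated by Alessandrini \cite{Al2}. For $\Delta_pu=0$ it was proved by Alessandrini \cite{Al1}, Bojarski and Iwaniec \cite{BI}, and Manfredi \cite{Man}. Alessandrini and Sigalotti \cite{AS} allowed Lipschitz coefficients, and Guo and Kar \cite{GK} obtained quantitative results for equations with a drift or a Lipschitz weight. These results for $p\neq2$ rest on second order information about $u$, typically a Beltrami equation for its complex gradient, and this is not available when $\alpha$ is only measurable. We refer to \cite{GM,Li} for discussions of the problem.

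The proof has two parts, and neither differentiates the equation. In the first we construct a conjugate function $v$ for which the map $\Phi=(u,v)$, with Jacobian $J$, satisfies
\begin{equation}\label{dist}
|\nabla u|^p+|\nabla v|^{p'}\le KJ+H^p|u|^p .
\end{equation}
If $\cB=0$, the stream function will do. In general $\cA(x,u,\nabla u)$ is not divergence free, and we correct it by a vector field that is \emph{pointwise} small compared with $|\nabla u|^{p-1}$, up to a multiple of $|u|^{p-1}$. The correction comes from the duality between flows and cuts (see \cite{St}). For $p\le2$, the required inequality for cuts uses a solution of the natural growth equation of \cite{AP} as an auxiliary function.

In the second part we study \eqref{dist}. For $p=2$ it says that $0$ is a quasiregular value of $\Phi$ in the sense of Kangasniemi and Onninen \cite{KO}, and one can estimate $\log\log(1/|\Phi|)$ as in the analytic proofs of Reshetnyak's theorem (see \cite{OZ}). For $p\ne2$ the two components of $\Phi$ scale differently, and their ratio depends on the unknown frequency of $u$. The new idea is to build this frequency into the geometry of the target. A solution that has dropped to the size $e^{-L}$ is expected to have frequency of order at most $L$. Accordingly, we replace circles by ellipses with semi-axes $e^{-L}$ and $e^{-(p-1)L}L^{p-2}$. With this choice the powers of $L$ balance exactly, and $\log L(\Phi)$ turns out to be a Sobolev function. A degree argument then shows that the sublevel sets of $|\Phi|$ shrink at a polynomial rate.

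We end the introduction with an application to the eigenvalue problem
\begin{equation}\label{eig}
-\Delta_pu=\lambda|u|^{p-2}u\ \text{ in }\Om,\qquad u\in W^{1,p}_0(\Om)\setminus\{0\},
\end{equation}
in a bounded domain. The variational eigenvalues are
\[
\lambda_k=\inf_A\ \max_{u\in A}\int_\Om|\nabla u|^pdx,
\]
where $A$ runs over the compact symmetric subsets of $\{u\in W^{1,p}_0(\Om):\|u\|_{L^p}=1\}$ of Krasnoselskii genus at least $k$. A nodal domain of $u$ is a component of $\{u\neq0\}$. Dr\'abek and Robinson \cite{DR} obtained the bound $2k-2$, $k\ge2$, for the number of nodal domains of a $k$-th eigenfunction, and Courant's bound $k$ under the hypothesis of unique continuation. In the plane that hypothesis can now be dropped.

\begin{theorem}\label{courant}
Let $\Om\subset\RR^2$ be a bounded domain and let $1<p<\infty$. The zero set of any solution of \eqref{eig} has measure zero. If $\lambda\le\lambda_k$, then the solution has at most $k$ nodal domains.
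\end{theorem}

\section{Assumptions on $\cA$, $\cB$, $h$, and preliminary results}\label{Sec2}

Throughout, $\cA$ and $\cB$ are Carath\'eodory functions on $\Om\times\RR\times\RR^2$, and $\Lambda_0,\Lambda_1>0$, $b_0\ge0$ are constants.

\medskip
\noindent{\bf Assumption 1.} For a.e.\ $x$ and all $s,\xi$,
\begin{equation}\label{Acond}
\begin{gathered}
\cA(x,s,\xi)\cdot\xi\ge\Lambda_0|\xi|^p-h(x)^p|s|^p,\\
|\cA(x,s,\xi)|\le\Lambda_1|\xi|^{p-1}+h(x)^{p-1}|s|^{p-1}.
\end{gathered}
\end{equation}

\noindent{\bf Assumption 2.} For a.e.\ $x$ and all $s,\xi$,
\begin{equation}\label{Bcond}
|\cB(x,s,\xi)|\le b_0|\xi|^p+h(x)|\xi|^{p-1}+h(x)^p|s|^{p-1}.
\end{equation}

\noindent{\bf Assumption 3.} We have $h\ge1$. If $p>2$, then $h\in L^p_{\loc}(\Om)$. If $1<p\le2$, then there is $\ep>0$ such that $h^{1+\ep}\in\MM(D)$ for every disc $D\Subset\Om$.

\medskip
By a \emph{solution} of \eqref{gen} we mean a continuous function $u\in W^{1,p}_{\loc}(\Om)$ that satisfies the equation in $\mathcal D'(\Om)$. We set
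\[
X=\cA(x,u,\nabla u)\in L^{p'}_{\loc},\qquad f=\cB(x,u,\nabla u)\in L^1_{\loc},
\]
so that $-\dv X=f$. Compactly supported functions in $W^{1,p}\cap L^\infty$ can be used as test functions. The solutions in Theorem \ref{model} are continuous, by Morrey's inequality if $p>2$ and by the classical theory \cite{Se,LU} otherwise.

Equation \eqref{kpz} satisfies the assumptions with $h=1$. For $p\le2$, equation \eqref{schr} satisfies them with $h=1+|\sigma|^{1/p}$, because $L^r(D)\subset\MM(D)$ when $r>2$. For $p>2$ and $\sigma=\dv F$, equation \eqref{schr} means \eqref{gen} with
\[
\cA=\alpha|\xi|^{p-2}\xi+|s|^{p-2}sF,\qquad\cB=-(p-1)|s|^{p-2}F\cdot\xi .
\]
By Young's inequality the assumptions then hold with $h=C(1+|F|^{\frac1{p-1}})$.

We will use the following consequence of \cite[Theorem 1.1(ii) and Lemma 2.6]{AP}.

\begin{theorem}[\cite{AP}]\label{APthm}
Let $D$ be a disc and let $g\in\MM(D)$. If $c_0>0$ is small enough, then there is $U\in W^{1,p}_0(D)$ with $|\nabla U|\in\MM(D)$ and
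\[
-\Delta_pU=|\nabla U|^p+c_0|g|^p\quad\text{in }\mathcal D'(D).
\]
\end{theorem}

We also need the standard Caccioppoli inequality.

\begin{lemma}\label{cacc}
Let $u$ be a solution and let $x_0\in\Om$, $B_r=B_r(x_0)$. There are $r_1,\delta_1,C>0$, independent of $u$, such that
\[
\int_{B_r}|\nabla u|^pdx\le Cr^{-p}\int_{B_{2r}}|u|^pdx
\]
whenever $r<r_1$ and $|u|\le\delta_1$ in $B_{2r}$.
\end{lemma}

\begin{proof}
Let $\eta$ be a standard cutoff function for the pair $B_r\subset B_{2r}$, and test the equation with $\eta^pu$. If $b_0\delta_1\le\Lambda_0/2$, Young's inequality gives
\[
\int\eta^p|\nabla u|^pdx\le C\int|\nabla\eta|^p|u|^pdx+C\int h^p|\eta u|^pdx .
\]
The last term can be absorbed, since $\int h^p|\varphi|^p\le o(1)\int|\nabla\varphi|^p$ as $r\to0$, uniformly in $\varphi\in W^{1,p}_0(B_{2r})$. For $p>2$ this follows from Morrey's inequality. For $p\le2$ it follows from \eqref{mult}, Poincar\'e's inequality, and
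\[
\int h^p|\varphi|^pdx\le\Big(\int h^{p(1+\ep)}|\varphi|^pdx\Big)^{\frac1{1+\ep}}\Big(\int|\varphi|^pdx\Big)^{\frac\ep{1+\ep}}.\qedhere
\]
\end{proof}

The next lemma is the first of our two main tools. For a pair of functions $(u,v)$ we write $J=\partial_1u\,\partial_2v-\partial_2u\,\partial_1v$.

\begin{lemma}\label{conj}
Let $u$ be a solution with $u(x_0)=0$. Then there are a disc $B\Subset\Om$ centered at $x_0$, functions $v\in W^{1,p'}(B)$ and $0\le H\in\MM(B)$, and a constant $K$, such that \eqref{dist} and
\begin{equation}\label{vbound}
|\nabla v|^{p'}\le K|\nabla u|^p+H^p|u|^p
\end{equation}
hold a.e.\ in $B$.
\end{lemma}

\begin{proof}
Fix a disc $B_0\Subset\Om$ centered at $x_0$, of radius at most $1$. We first choose a vector field $\Gamma\in L^{p'}(B_0,\RR^2)$. If $p>2$, let $\Gamma=\frac{x}{2\pi|x|^2}*(h^p\chi_{B_0})$. It lies in $L^{p'}(B_0)$ because $p'<2$, and
\begin{equation}\label{Gam1}
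\dv\Gamma=h^p\quad\text{in }B_0.
\end{equation}
If $p\le2$, apply Theorem \ref{APthm} with $g=h^{1+\ep}$ and let $\Gamma=-|\nabla U|^{p-2}\nabla U$. Then
\begin{equation}\label{Gam2}
\dv\Gamma=|\Gamma|^{p'}+c_0h^{p(1+\ep)}\quad\text{in }B_0.
\end{equation}
In both cases $\gamma:=h^{p-1}+|\Gamma|\ge1$ satisfies $\gamma^{\frac1{p-1}}\in\MM(B_0)$. Put
\[
f_*=b_0|\nabla u|^p+h|\nabla u|^{p-1}+h^p|u|^{p-1},\qquad \mu(E)=\int_Eh^pdx .
\]
We will show that for a small concentric disc $B\subset B_0$ and all $\zeta\in C_c^\infty(B)$,
\begin{equation}\label{cut}
\int_Bf_*|\zeta|\,dx\le\int_BG\,|\nabla\zeta|\,dx,\qquad G:=\frac{\Lambda_0}4|\nabla u|^{p-1}+C\gamma|u|^{p-1}.
\end{equation}

\medskip
\noindent{\bf Step 1.} Inequality \eqref{cut} implies the lemma. Indeed, $|f|\le f_*$, so the functional $\nabla\zeta\mapsto\int f\zeta\,dx$ has norm at most one on a subspace of $L^1(G\,dx;\RR^2)$. By the Hahn--Banach theorem there is a vector field $Z$ with
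\[
|Z|\le G\ \text{ a.e.},\qquad\int Z\cdot\nabla\zeta\,dx=\int f\zeta\,dx\quad\forall\zeta\in C_c^\infty(B).
\]
Thus $Y=X-Z\in L^{p'}(B,\RR^2)$ is divergence free, and there is $v\in W^{1,p'}(B)$ with $\nabla v=(-Y_2,Y_1)$. By \eqref{Acond} and Young's inequality,
\[
J=Y\cdot\nabla u\ge\frac{\Lambda_0}2|\nabla u|^p-C\gamma^{p'}|u|^p,\qquad|\nabla v|^{p'}\le C|\nabla u|^p+C\gamma^{p'}|u|^p .
\]
This gives \eqref{dist} and \eqref{vbound} with $H=C\gamma^{\frac1{p-1}}$.

\medskip
\noindent{\bf Step 2.} We reduce \eqref{cut} to an estimate on Jordan domains. Fix $\zeta$. By Sard's theorem, for a.e.\ $t>0$ the set $\{|\zeta|=t\}$ is a finite union of disjoint smooth Jordan curves. The Jordan domains $E$ bounded by these curves are compactly contained in $B$, and they cover $\{|\zeta|>t\}$.

By the coarea formula, a subsequence of the mollifications of a given $L^1$ function converges in $L^1(\{|\zeta|=t\})$ for a.e.\ $t$. Hence we may assume that $u$ is absolutely continuous on $\partial E$, with tangential derivative bounded by $|\nabla u|$. For the same reason, the divergence theorem holds on $E$ for each of the countably many vector fields used below. Set
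\[
I=\int_Ef_*\,dx,\qquad P=\int_{\partial E}|\nabla u|^{p-1}d\mathcal H^1,\qquad Q=\int_{\partial E}\gamma|u|^{p-1}d\mathcal H^1,
\]
and $M=I+P+Q$, which we may take to be finite and positive. It is enough to prove that, given $\delta>0$, we can choose $B$ and $C_\delta$, independent of $E$, so that
\begin{equation}\label{goal}
I\le\delta M+C_\delta Q .
\end{equation}
For small $\delta$ this gives $I\le\frac{\Lambda_0}4P+CQ$. Summing over the domains $E$ and integrating in $t$ then gives \eqref{cut}.

From now on $k$ runs over the numbers $2^j$, $j\in\mathbb Z$, and the constants $C$ do not depend on $B$, $E$, or $k$. Let $T_k(u)=\max\{-k,\min\{u,k\}\}$. The divergence theorem for $T_k(u)X$ and \eqref{Acond} give
\begin{equation}\label{energy}
\begin{aligned}
\Lambda_0\int_{E\cap\{|u|<k\}}|\nabla u|^pdx&\le k\int_{\partial E}|X|\,d\mathcal H^1+k\int_E\big(|f|+h^p|u|^{p-1}\big)dx\\
&\le CkM .
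\end{aligned}
\end{equation}
In particular, with $S=\max_{\overline E}|u|$,
\begin{equation}\label{energy2}
\int_E|\nabla u|^pdx\le CSM .
\end{equation}
Let $E_k=E\cap\{k/2\le|u|<k\}$ and $m_k=k^{p-1}\mu(E_k)$. By H\"older's inequality and \eqref{energy},
\[
\int_{E_k}h|\nabla u|^{p-1}dx\le Cm_k^{1/p}M^{1/p'}.
\]
Since $f_*=0$ a.e.\ on $\{u=0\}$, it follows that
\begin{equation}\label{sum}
I\le CM\sup_B|u|+C\sum_k\big(m_k+m_k^{1/p}M^{1/p'}\big).
\end{equation}
Both $\sup_B|u|$ and $\mu(B)$ tend to zero as $B$ shrinks to $x_0$.

\medskip
\noindent{\bf Step 3.} Let $p>2$, and put $m=S^{p-1}\mu(E)$. We have $m_k\le k^{p-1}\mu(E)$, and $m_k=0$ for $k>2S$. So the sum in \eqref{sum} is at most $C(m+m^{1/p}M^{1/p'})$. By Young's inequality, \eqref{goal} will follow from
\begin{equation}\label{mbound}
m\le C\mu(B)M+CQ .
\end{equation}
Let $S_0=\max_{\partial E}|u|$. There are three cases.

Suppose that $S>2S_0$. Morrey's inequality for $(|u|-S_0)_+\in W^{1,p}_0(E)$ and \eqref{energy2} give $S^p\le CSM$. Hence $m\le C\mu(B)M$.

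Suppose that $S\le2S_0$ and $|u|\ge S_0/2$ on $\partial E$. By \eqref{Gam1} we have $\mu(E)\le\int_{\partial E}|\Gamma|\,d\mathcal H^1$. Hence $m\le CQ$.

In the remaining case $S\le2S_0$, and $\partial E$ contains an arc on which $|u|\ge S_0/2$ and at whose endpoints $|u|$ equals $S_0$ and $S_0/2$. If its length is at least $1$, then $S_0^{p-1}\le CQ$. Otherwise, as $p-1>1$, H\"older's inequality on the arc gives $S_0^{p-1}\le CP$. Either way $m\le C\mu(B)M$. This proves \eqref{mbound}.

\medskip
\noindent{\bf Step 4.} Let $p\le2$. Put $\ell_k=k^{1-p}M$ and $w_k=\min\{1,(2|u|/k-1)_+\}$. By \eqref{energy} and the definition of $Q$,
\begin{equation}\label{wk}
\int_E|\nabla w_k|^pdx+\int_{\partial E}\gamma w_k\,d\mathcal H^1\le C\ell_k .
\end{equation}
The divergence theorem for $w_k^p\Gamma$ and \eqref{Gam2} give
\begin{align*}
\int_Ew_k^p\big(|\Gamma|^{p'}+c_0h^{p(1+\ep)}\big)dx&\le\int_{\partial E}w_k^p|\Gamma|\,d\mathcal H^1+p\int_Ew_k^{p-1}|\Gamma||\nabla w_k|\,dx\\
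&\le C\ell_k+\int_Ew_k^p|\Gamma|^{p'}dx .
\end{align*}
Thus, for $A_k=E\cap\{|u|\ge k\}$,
\begin{equation}\label{weak1}
|A_k|\le\int_{A_k}h^{p(1+\ep)}dx\le C\ell_k .
\end{equation}
Next apply the Sobolev inequality in $BV(\RR^2)$ to $w_k\chi_E$. Since $\nabla w_k=0$ a.e.\ in $E\setminus A_{k/2}$, we get from \eqref{wk} and \eqref{weak1} that
\[
|A_k|^{1/2}\le C\int_E|\nabla w_k|\,dx+C\int_{\partial E}w_k\,d\mathcal H^1\le C\ell_k^{1/p}|A_{k/2}|^{1/p'}+C\ell_k\le C\ell_k .
\]
Combining this with \eqref{weak1} by H\"older's inequality, we find $\mu(A_k)\le C\ell_k^{1+\ep'}$, where $\ep'=\ep/(1+\ep)$. As $E_k\subset A_{k/2}$,
\[
\frac{m_k}M=\frac{\mu(E_k)}{\ell_k}\le C\min\Big\{\ell_k^{\ep'},\ \frac{\mu(B)}{\ell_k}\Big\}.
\]
The numbers $\ell_k$ form a geometric progression with ratio $2^{1-p}$. Split the sum in \eqref{sum} at $\ell_k=\mu(B)^{1/(1+\ep')}$. When $\mu(B)\le1$, we find that it is at most $C\mu(B)^cM$ for some $c=c(p,\ep)>0$. This proves \eqref{goal}, and with it the lemma.
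\end{proof}

\section{The general equation and the main theorem}\label{Sec3}

In view of the discussion after Assumption 3, the following result contains Theorem \ref{model}.

\begin{theorem}\label{main}
Let $\Om\subset\RR^2$ be a connected open set, let $1<p<\infty$, and suppose that Assumptions 1, 2, and 3 hold. Let $u$ be a solution of \eqref{gen}.

\noindent{\rm (i)} If $u$ vanishes to infinite order at some point of $\Om$, or if $u=0$ on a set of positive measure, then $u\equiv0$.

\noindent{\rm (ii)} Suppose that \eqref{Acond} and \eqref{Bcond} hold with the terms containing $|s|$ omitted, and that $u$ is not constant. Then $u-u(x_0)$ does not vanish to infinite order at any $x_0\in\Om$, and $\nabla u\ne0$ a.e.\ in $\Om$.

\noindent{\rm (iii)} Suppose, in addition to the hypotheses of {\rm (ii)}, that $\cB=0$ and $\Om$ is simply connected. Then $u={\rm Re}\,(g\circ\chi)$, where $\chi$ is a homeomorphism of $\Om$ onto a planar domain and $g$ is holomorphic.
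\end{theorem}

Our second tool is the following proposition. Its proof is postponed to the end of the paper.

\begin{proposition}\label{pair}
Let $B$ be a disc and let $0\le H\in\MM(B)$. Suppose that $\Phi=(u,v)\in W^{1,p}(B)\times W^{1,p'}(B)$ satisfies \eqref{dist} a.e.\ in $B$, and that $\Phi$ is not zero a.e. Then the following hold.

\noindent{\rm (a)} For almost every concentric disc $D\Subset B$, the trace of $\Phi$ on $\partial D$ is continuous and has no zeros. If $N$ is its winding number about $0$, then
\begin{equation}\label{degree}
\int_D\rho(\Phi)J\,dx=N\int_{\RR^2}\rho\,dy
\end{equation}
for all smooth $\rho$ supported in a small neighborhood of $0$, which depends on $D$.

\noindent{\rm (b)} For every concentric disc $B'\Subset B$ there are $C,\kappa>0$ such that
\[
|\{x\in B':|\Phi(x)|<\tau\}|\le C\tau^\kappa\qquad\forall\tau>0 .
\]
\end{proposition}

\noindent{\bf Proof of Theorem \ref{main}(i).} Suppose first that $u$ vanishes to infinite order at $x_0$, and write $B_r=B_r(x_0)$. Then $u(x_0)=0$. Let $B$, $v$, $H$ be as in Lemma \ref{conj}. By Lemma \ref{cacc}, $\int_{B_r}|\nabla u|^p=O(r^N)$ for every $N$. By \eqref{mult}, applied to $u$ times a cutoff function, the same holds for $\int_{B_r}H^p|u|^p$. By \eqref{vbound} it then holds for $\int_{B_r}|\nabla v|^{p'}$.

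Poincar\'e's inequality now shows that the means of $v$ over $B_r$ converge as $r\to0$, faster than any power of $r$. Subtracting the limit from $v$, we obtain $\int_{B_r}|\Phi|=O(r^N)$ for every $N$. Thus, for every $N$ and all small $r$, we have $|\Phi|<r^N$ on at least half of $B_r$. If $\Phi$ were not zero a.e.\ in $B$, Proposition \ref{pair}(b) would give $r^2\le Cr^{N\kappa}$ for all small $r$. This is false for large $N$. Hence $u=0$ in $B$.

So the interior $O$ of $\{u=0\}$ is nonempty. Let $x_1\in\Om\cap\overline O$. Then $u(x_1)=0$, and we apply Lemma \ref{conj} at $x_1$. The resulting disc $B$ contains a smaller disc on which $u=0$. By \eqref{vbound}, $v$ is constant there, and we may take this constant to be zero. Then $\Phi$ vanishes on a set of positive measure, so $\Phi=0$ a.e.\ in $B$ by Proposition \ref{pair}(b). Thus $x_1\in O$. As $\Om$ is connected, $u\equiv0$.

Suppose next that $\{u=0\}$ has positive measure, and let $x_0$ be one of its density points. We argue as in \cite{FG}. The inequalities of Sobolev and H\"older, followed by Lemma \ref{cacc}, give
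\[
\int_{B_r}|u|^pdx\le o(1)\,r^p\int_{B_r}|\nabla u|^pdx\le o(1)\int_{B_{2r}}|u|^pdx\qquad\text{as }r\to0 .
\]
By iteration, $u$ vanishes to infinite order at $x_0$. Hence $u\equiv0$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}(ii).} For every constant $c$, the function $u-c$ solves an equation satisfying Assumptions 1--3. So the first assertion follows from part (i).

Suppose that $x_0$ is a density point of $\{\nabla u=0\}$. Apply Lemma \ref{cacc} to $u-c$, where $c$ is the mean of $u$ over $B_{2r}$. Then use the Sobolev--Poincar\'e inequality with the exponent $\max\{1,2p/(p+2)\}<p$, and H\"older's inequality. We obtain
\[
\int_{B_r}|\nabla u|^pdx\le o(1)\int_{B_{2r}}|\nabla u|^pdx\qquad\text{as }r\to0 .
\]
Thus $|\nabla u|$, and hence $u-u(x_0)$, vanishes to infinite order at $x_0$. This contradicts the first assertion.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}(iii).} Now $X$ is divergence free, so there is $v\in W^{1,p'}_{\loc}(\Om)$ with $\nabla v=(-X_2,X_1)$. Then \eqref{dist} holds with $H=0$, and $J>0$ a.e.\ by part (ii). The field $X^*=(-\partial_2u,\partial_1u)$ is divergence free, and it satisfies
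\[
X^*\cdot\nabla v=J\ge c|\nabla v|^{p'},\qquad|X^*|\le C|\nabla v|^{p'-1}.
\]
Hence $v$ is continuous, by \cite{Se}.

Let $x\in\Om$ and $y=\Phi(x)$. By Proposition \ref{pair}(a), applied to $\Phi-y$, there are arbitrarily small discs $D$ centered at $x$ with $y\notin\Phi(\partial D)$. So the fibers of $\Phi$ are totally disconnected. Taking $\rho\ge0$ with $\rho(0)>0$ in \eqref{degree}, we see that $\Phi|_{\partial D}$ has positive winding number about $y$. So $\Phi(D)$ contains a neighborhood of $y$, and $\Phi$ is open. By Sto\"ilow's theorem (see \cite{LP}), a continuous open planar map with totally disconnected fibers has the form $g\circ\chi$, with $g$ and $\chi$ as stated.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{courant}.} The first assertion follows from Theorem \ref{model}(i). For the second we follow the argument of \cite{DR}. Suppose that $u$ has distinct nodal domains $D_1,\dots,D_{k+1}$. The functions $u_i=u\chi_{D_i}$ belong to $W^{1,p}_0(\Om)$, and testing \eqref{eig} with $u_i$ gives $\int|\nabla u_i|^p=\lambda\int|u_i|^p$. Let $A$ be the unit $L^p$ sphere in the span of $u_1,\dots,u_k$. It has genus $k$, and the Rayleigh quotient equals $\lambda$ at each of its points.

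Suppose that $A$ contains no critical point of the quotient. A short step along an odd pseudo-gradient field, followed by normalization, then maps $A$ onto a compact symmetric set of genus at least $k$ on which the quotient is less than $\lambda$. This is impossible, since $\lambda\le\lambda_k$. So $A$ contains an eigenfunction. It vanishes on the open set $D_{k+1}$, contrary to Theorem \ref{model}(i).\qed

\medskip
It remains to prove the proposition.

\medskip
\noindent{\bf Proof of Proposition \ref{pair}.} Put $q=p$ if $p<2$, and $q=\min\{p',3/2\}$ if $p\ge2$. Thus $1<q<2$ and $q\le\min\{p,p'\}$. Let $\Phi_j$ be mollifications of $\Phi$. They converge to $\Phi$ locally in $W^{1,p}\times W^{1,p'}$, so their Jacobians converge to $J$ in $L^1_{\loc}(B)$. Passing to a subsequence, we may assume that $\Phi_j\to\Phi$ a.e.\ in $B$, and uniformly on almost every concentric circle.

\medskip
\noindent{\bf Step 1.} We introduce coordinates in the target plane, whose points are denoted by $y=(s,t)$. Let
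\[
a(L)=e^{-L},\qquad b(L)=e^{-(p-1)L}L^{p-2}.
\]
These functions are chosen so that
\begin{equation}\label{balance}
abL^2=(aL)^p=(bL)^{p'}.
\end{equation}
Fix $L_0\ge1$ so large that $(p-1)/2\le-b'/b\le2(p-1)$ on $[L_0,\infty)$. The formulas
\[
s=a(L)\cos\theta,\qquad t=b(L)\sin\theta,\qquad L>L_0,\quad\theta\in\RR/2\pi\mathbb Z,
\]
define smooth coordinates on an open ellipse punctured at $0$. We set $L=L_0$ outside the ellipse, and $L(0)=\infty$. Differentiation gives
\begin{equation}\label{coord}
ds\wedge dt=-\nu\,ab\,dL\wedge d\theta,\qquad\nu=\cos^2\theta-\frac{b'}b\sin^2\theta ,
\end{equation}
and $\nu$ lies between two positive constants. The matrix expressing $(ds/a,\,dt/b)$ in terms of $(dL,d\theta)$ is bounded and has determinant $-\nu$. Therefore its inverse is bounded too.

We regard $L$, $\theta$, $a$, $b$, $\nu$ also as functions on $B$, by composing them with $\Phi$. On the set where $L_0<L<\infty$, put
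\[
G_1=\frac{|\nabla u|}{aL},\qquad G_2=\frac{|\nabla v|}{bL}.
\]
By the chain rule and the bound on the inverse matrix,
\begin{equation}\label{gradL}
|\nabla L|+|\nabla\theta|\le CL\,(G_1+G_2).
\end{equation}
Divide \eqref{dist} by $abL^2$, and use \eqref{balance} together with $|u|\le a\le aL$. We get
\begin{equation}\label{dist2}
G_1^p+G_2^{p'}\le\frac{KJ}{abL^2}+H^p .
\end{equation}

\medskip
\noindent{\bf Step 2.} Let $L_1=L_0+1$. We claim that for every concentric disc $B'\Subset B$,
\begin{equation}\label{loglog}
\int_{B'\cap\{L_1<L<\infty\}}\big(G_1^p+G_2^{p'}\big)dx<\infty .
\end{equation}
For $T>L_1$, let $\phi$ be a smooth nonincreasing function with $\phi=1$ on $[L_0,T]$ and $\phi=0$ on $[T+1,\infty)$. Put
\[
g(L)=\int_L^\infty\phi(z)z^{-2}dz,\qquad\text{so that}\quad0\le g\le\frac\phi L,\quad g'=-\frac\phi{L^2}.
\]
Fix a smooth function $\psi$ that vanishes near $L_0$ and equals $1$ on $[L_1,\infty)$. Then $\omega=\psi(L)g(L)\,d\theta$ is a smooth $1$-form with compact support in the target plane. By \eqref{coord},
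\[
d\omega=\frac{\phi}{\nu\,abL^2}\,ds\wedge dt\qquad\text{where }L>L_1 .
\]

Let $\eta\in C_c^\infty(B)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $B'$, and let $e=\max\{p,p'\}$. Stokes' theorem for $\Phi_j$ gives, in the limit,
\[
\int_B\eta^e\,\Phi^*d\omega=-\int_Bd(\eta^e)\wedge\Phi^*\omega .
\]
The set $\{L\le L_1\}$ contributes at most $C\int_B(|J|+|\nabla\Phi|)\,dx$ to either side. Here and in the rest of this step, $C$ is independent of $T$. On $W=\{L_1<L<\infty\}$ we have $|\Phi^*\omega|\le C\phi\,(G_1+G_2)$, by \eqref{gradL}. Multiply \eqref{dist2} by $\eta^e\phi/\nu$ and integrate over $W$. Since $H\in L^p(B)$, we obtain
\[
\int_W\eta^e\phi\,\big(G_1^p+G_2^{p'}\big)dx\le C+C\int_W\eta^{e-1}\phi\,(G_1+G_2)\,dx .
\]
The left side is finite, because $\phi=0$ for $L\ge T+1$. We also have $(e-1)p\ge e$ and $(e-1)p'\ge e$. So by Young's inequality the last integral can be absorbed, at the cost of a constant. Letting $T\to\infty$ proves \eqref{loglog}.

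\medskip
\noindent{\bf Step 3.} We prove (a). Take $B'$ so large that $\Phi\ne0$ on a subset of $B'$ of positive measure. For integers $T>L_1$ let
\[
w_T=\log\min\{\max\{L,L_1\},T\}.
\]
Each $w_T$ is a Lipschitz function of $\Phi$. By \eqref{gradL} and \eqref{loglog}, $|\nabla w_T|$ is dominated by a single function in $L^q(B')$. Moreover, the $w_T$ are uniformly bounded on a fixed set of positive measure. By Poincar\'e's inequality and monotone convergence, $\sup_Tw_T\in L^1(B')$.

By Fubini's theorem, on almost every concentric circle $\partial D\subset B'$ the $w_T$ are bounded in $W^{1,1}(\partial D)$. Hence they are uniformly bounded there. As $w_T=\log T$ at a zero of $\Phi$, the continuous trace of $\Phi$ on $\partial D$ has no zeros.

Fix such a disc $D$ for which also $\Phi_j\to\Phi$ uniformly on $\partial D$. Choose $\delta_0>0$ with $|\Phi|>2\delta_0$ on $\partial D$, and let $V=\{|y|<\delta_0\}$. For $\rho\in C_c^\infty(V)$ and large $j$, identity \eqref{degree} holds for the smooth map $\Phi_j$, by the classical degree formula. Letting $j\to\infty$ proves (a). The same approximation shows that $\rho(\Phi)\in W^{1,q}_0(D)$.

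\medskip
\noindent{\bf Step 4.} We prove (b). Take $D\supset B'$ as in Step 3. For a measurable set $S\subset D$ put
\[
\cp(S)=\inf\Big\{\int_D|\nabla\varphi|^qdx:\ \varphi\in W^{1,q}_0(D),\ \varphi\ge1\text{ a.e.\ on }S\Big\}.
\]
For $a,r>0$, where $a$ is now a free parameter, define
\begin{gather*}
R(a,r)=\{(s,t):|s|<a,\ |t|<a^{p-1}r^{2-p}\},\\
S(a,r)=\{x\in D:\Phi(x)\in R(a,r)\}.
\end{gather*}
By the last sentence of Step 3, the preimage in $D$ of a small neighborhood of $0$ has finite capacity. Choosing first $r_0$ large and then $a_0$ small, we can therefore arrange that $(a,r)=(a_0,r_0)$ satisfies
\begin{equation}\label{adm}
r\le r_0,\qquad R(a,r)\subset V,\qquad\cp(S(a,r))\le r^{2-q}.
\end{equation}
We claim that there is $\vartheta\in(0,1/4)$ such that \eqref{adm} for $(a,r)$ implies \eqref{adm} for $(\vartheta a,r/2)$. The constants below do not depend on $a$, $r$, or the index $j$.

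Assume \eqref{adm}. Then
\begin{equation}\label{size}
|S(a,r)|\le Cr^2,\qquad\int_{S(a,r)}H^pdx\le Cr^{2-p}.
\end{equation}
The first bound follows from Sobolev's inequality. For $p<2$ the second follows from \eqref{mult} and Poincar\'e's inequality, since $q=p$. For $p\ge2$ it holds because $H\in L^p(B)$ and $r\le r_0$.

For $j\ge0$ let
\[
a_j=2^{-j}a,\qquad b_j=a_j^{p-1}r^{2-p},\qquad R_j=R(a_j,r),\qquad S_j=S(a_j,r).
\]
Choose $\rho_j\in C_c^\infty(R_j)$ with $0\le\rho_j\le1$, $\rho_j=1$ on $R_{j+1}$, $|\partial_s\rho_j|\le C/a_j$, and $|\partial_t\rho_j|\le C/b_j$. For $j\ge1$, multiply \eqref{dist} by $\rho_{j-1}(\Phi)$ and integrate over $D$. By \eqref{degree} and \eqref{size},
\[
\int_{S_j}\big(|\nabla u|^p+|\nabla v|^{p'}\big)dx\le C|N|a_jb_j+Ca_j^pr^{2-p}\le Ca_j^pr^{2-p}.
\]
Since $(a_j/r)^p=(b_j/r)^{p'}$, this can be written as
\[
\int_{S_j}\Big[\Big(\frac{r|\nabla u|}{a_j}\Big)^p+\Big(\frac{r|\nabla v|}{b_j}\Big)^{p'}\Big]dx\le Cr^2 .
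\]
As $q\le\min\{p,p'\}$ and $|S_j|\le Cr^2$, it follows that
\[
\int_D|\nabla[\rho_j(\Phi)]|^qdx\le Cr^{2-q}.
\]
The gradient of $\rho_j(\Phi)$ vanishes outside $S_j\setminus S_{j+1}$, and these sets are disjoint. The function $\frac1m\sum_{j=1}^m\rho_j(\Phi)\in W^{1,q}_0(D)$ equals $1$ on $S_{m+1}$. Hence
\[
\cp(S_{m+1})\le Cm^{1-q}r^{2-q}\le(r/2)^{2-q}
\]
for a fixed large $m$. With $\vartheta=2^{-m-2}$ we have $R(\vartheta a,r/2)\subset R_{m+1}$, and the claim follows.

By induction, \eqref{adm} holds for $(\vartheta^ja_0,2^{-j}r_0)$ for every $j$. By \eqref{size},
\[
|S(\vartheta^ja_0,2^{-j}r_0)|\le C4^{-j}.
\]
The rectangle $R(\vartheta^ja_0,2^{-j}r_0)$ contains the disc $\{|y|<c\,\vartheta_1^j\}$, where $c>0$ and $\vartheta_1=\min\{\vartheta,2^{p-2}\vartheta^{p-1}\}<1$. This proves (b), with $\kappa=\log4/\log(1/\vartheta_1)$.\qed

\begin{thebibliography}{JMV}

\bibitem[AP]{AP} K. Adimurthi and N. C. Phuc, \emph{Quasilinear equations with natural growth in the gradients in spaces of Sobolev multipliers}, Calc. Var. Partial Differential Equations {\bf 57} (2018).

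\bibitem[Al1]{Al1} G. Alessandrini, \emph{Critical points of solutions to the $p$-Laplace equation in dimension two}, Boll. Un. Mat. Ital. A (7) {\bf 1} (1987), 239--246.

\bibitem[Al2]{Al2} G. Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl. {\bf 386} (2012), 669--676.

\bibitem[AS]{AS} G. Alessandrini and M. Sigalotti, \emph{Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad. Sci. Fenn. Math. {\bf 26} (2001), 249--266.

\bibitem[BN]{BN} L. Bers and L. Nirenberg, \emph{On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications}, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, Rome, 1955, 111--140.

\bibitem[BI]{BI} B. Bojarski and T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. {\bf 19} (1987), 25--38.

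\bibitem[DR]{DR} P. Dr\'abek and S. B. Robinson, \emph{On the generalization of the Courant nodal domain theorem}, J. Differential Equations {\bf 181} (2002), 58--71.

\bibitem[FG]{FG} D. G. de Figueiredo and J.-P. Gossez, \emph{Strict monotonicity of eigenvalues and unique continuation}, Comm. Partial Differential Equations {\bf 17} (1992), 339--346.

\bibitem[GM]{GM} S. Granlund and N. Marola, \emph{On the problem of unique continuation for the $p$-Laplace equation}, Nonlinear Anal. {\bf 101} (2014), 89--97.

\bibitem[GK]{GK} C.-Y. Guo and M. Kar, \emph{Quantitative uniqueness estimates for $p$-Laplace type equations in the plane}, Nonlinear Anal. {\bf 143} (2016), 19--44.

\bibitem[JMV]{JMV} B. J. Jaye, V. G. Maz'ya, and I. E. Verbitsky, \emph{Quasilinear elliptic equations and weighted Sobolev--Poincar\'e inequalities with distributional weights}, Adv. Math. {\bf 232} (2013), 513--542.

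\bibitem[KO]{KO} I. Kangasniemi and J. Onninen, \emph{A single-point Reshetnyak's theorem}, Trans. Amer. Math. Soc. {\bf 378} (2025).

\bibitem[LU]{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, New York, 1968.

\bibitem[Li]{Li} P. Lindqvist, \emph{A nonlinear eigenvalue problem}, Topics in Mathematical Analysis, World Scientific, 2008, 175--203.

\bibitem[LP]{LP} R. Luisto and P. Pankka, \emph{Sto\"ilow's theorem revisited}, Expo. Math. {\bf 38} (2020), 303--318.

\bibitem[Man]{Man} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. {\bf 103} (1988), 473--479.

\bibitem[Ma]{Ma} O. Martio, \emph{Counterexamples for unique continuation}, Manuscripta Math. {\bf 60} (1988), 21--47.

\bibitem[Mi]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. {\bf 54} (1974), 105--117.

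\bibitem[OZ]{OZ} J. Onninen and X. Zhong, \emph{Mappings of finite distortion: a new proof for discreteness and openness}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 138} (2008), 1097--1102.

\bibitem[Se]{Se} J. Serrin, \emph{Local behavior of solutions of quasi-linear equations}, Acta Math. {\bf 111} (1964), 247--302.

\bibitem[St]{St} G. Strang, \emph{Maximal flow through a domain}, Math. Programming {\bf 26} (1983), 123--143.

\end{thebibliography}
\end{document}
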